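\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\mat}{Mat}
\DeclareMathOperator{\rel}{Rel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Min}{Min}
\def\mQ{{\mathbb Q}}
\def\mR{{\mathbb R}}
\def\mZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\grp#1{\langle #1\rangle}

\begin{document}

\title{On the isomorphism problem for Euclidean lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a lattice of rank $n$, given by a rational Gram matrix. Whether two such lattices are isometric can be decided in time $n^{O(n)}$, and it has been an open question whether time $2^{O(n)}$ suffices (factors polynomial in the input size are omitted). We prove that it does: a canonical form of $L$ and generators of its automorphism group can be computed deterministically in time $2^{O(n)}$. The main step is to construct an isometry invariant family of $2^{O(n)}$ subspaces whose dimensions lie between $n/3$ and $2n/3$.
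\end{abstract}

\maketitle

\section{Introduction}

A \emph{lattice} of rank $n$ is a free abelian group $L$ of rank $n$ with a positive definite rational valued scalar product. It is specified by the Gram matrix of a basis. The \emph{Lattice Isomorphism Problem} asks whether two given lattices are isometric, that is, whether their Gram matrices satisfy $Q'=g^TQg$ for some $g\in\GL_n(\mZ)$. The problem is at least as hard as Graph Isomorphism~\cite{DSV}, and its presumed difficulty underlies a number of cryptographic constructions~\cite{DW}. In the running times quoted in this section, we omit a factor polynomial in the input size.

A shortest vector of a lattice can be found in time $2^{O(n)}$, by a randomized algorithm~\cite{AKS} and also by a deterministic one~\cite{MV}. Less is known about isomorphism. The backtrack search of~\cite{PS} works well in small ranks. The canonical form of~\cite{DHVW} is obtained from a graph with exponentially many vertices, which leads to the bound $\exp(n^{O(1)})$. Single exponential algorithms are available in special cases, for instance when one of the lattices is $\mZ^n$, see~\cite{BGPS}.

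The work closest to ours is that of I.~Haviv and O.~Regev~\cite{HR}, who solved the general problem in time $n^{O(n)}$. Their algorithm lists all isometries. Since $\mZ^n$ has $2^nn!$ automorphisms, no algorithm of this kind can be substantially faster. It has remained open whether the decision problem can be solved in time $2^{O(n)}$. As far as we know, later improvements affect only the constant in the exponent, and no bound $2^{o(n\log n)}$ has been proved, even for randomized algorithms. We answer the question in the affirmative.

\begin{theorem}\label{main}
There is a deterministic algorithm which, given a lattice $L$ of rank $n$ by a Gram matrix of size $s$, finds in time $2^{O(n)}s^{O(1)}$ generators of the group $\aut(L)$ and a basis of $L$ whose Gram matrix depends only on the isometry class of $L$. In particular, within the same time one can test whether two lattices are isometric and find the coset of all isometries between them.
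\end{theorem}

Let us call a subspace $W$ of the space $\mQ L$ \emph{balanced} if $n/3\le\dim W\le 2n/3$. Given such a subspace, one can treat the lattices $L\cap W$ and $L/W$ recursively and then consider the way in which they are glued together. For this to work, $W$ has to be taken from a family that is invariant and not too large. Thus Theorem~\ref{main} is reduced (Section~\ref{scan}) to the following statement.

\begin{theorem}\label{split}
There is an absolute constant $c$ and a deterministic algorithm which, given a lattice $L$ of rank $n\ge 2$, finds in time $2^{O(n)}s^{O(1)}$ a nonempty set $\cF(L)$ of at most $2^{cn}$ balanced subspaces, so that every isometry $L\to L'$ takes $\cF(L)$ to $\cF(L')$.
\end{theorem}

The bound $2^{cn}$ is best possible up to the value of $c$ (Remark~\ref{sharp}). A finite group of rational matrices preserves a lattice and a positive definite rational form, so we also obtain the corollary below. None of our proofs depends on the classification of finite simple groups.

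\begin{corollary}
For $n\ge 2$, every finite subgroup of $\GL_n(\mQ)$ has a subgroup of index at most $2^{cn}$ that leaves a balanced subspace invariant.
\end{corollary}

Theorem~\ref{split} is proved in Section~\ref{sproof}. One step of the proof resembles the method by which H.~Li, I.~Ponomarenko, and P.~Zeman~\cite{LPZ} bounded the Weisfeiler-Leman dimension of schurian polyhedral graphs. They represent an object by an invariant finite subset of a sphere and fix a few of its points. The points at prescribed distances from the fixed ones lie in an intersection of spheres, and geometry limits what this intersection can contain. In their three-dimensional setting, two fixed points leave at most two candidates. In dimension $n$, the same conclusion would require about $n$ fixed points, each chosen among exponentially many lattice vectors, which is too expensive. In Section~\ref{ssph}, we show that far fewer points suffice if the distances are chosen extremally and the conclusion is weakened: the intersection is covered by few sets of low rank (Theorem~\ref{descent}). Reduction modulo~$2$ then turns this covering into a much smaller invariant set of vectors. We repeat the process until a balanced subspace appears.

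Some ideas are borrowed. Recursion on a sublattice and its quotient occurs in~\cite{HR}, and the use of closest pairs is standard in testing congruence of point sets, see~\cite{BK}. The treatment of the gluing adapts the divide-and-conquer method of E.~Luks~\cite{Luks}, in the canonical version of~\cite{BL}. We have made no attempt to optimize the constants, and our algorithm, unlike that of~\cite{HR}, uses exponential space.

The notation and the standard facts that we use are collected in Section~\ref{sprel}. For general background on lattices, the reader may consult~\cite{CS}.

\section{Lattices}\label{sprel}

\subsection{Notation}
All logarithms are to base $2$. For integers $i<j$, we put $(i,j]=\{i+1,\ldots,j\}$. The scalar product of vectors $x$ and $y$ is written $x\cdot y$, and $\|x\|^2=x\cdot x$. The linear span of a set $Z$ of vectors is denoted by $\grp{Z}$, and $\rk Z=\dim\grp{Z}$.

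A basis $B$ of a lattice $L$ is regarded as a row of vectors. An automorphism of $L$ takes $B$ to $Bg$ for some $g\in\GL_n(\mZ)$. This identifies $\aut(L)$ with the finite group of all $g$ such that $g^TQg=Q$, where $Q$ is the Gram matrix of $B$.

\subsection{Sublattices and quotients}
For a subspace $W$ of $\mQ L$, denote by $\pi_W$ the orthogonal projection onto $W^\bot$. Then $L\cap W$ and $L/W:=\pi_W(L)$ are lattices of ranks $\dim W$ and $n-\dim W$. A basis of $L\cap W$, followed by any preimages in $L$ of the vectors of a basis of $L/W$, is a basis of $L$. If $W\subseteq W'$, then $\pi_{W'}\pi_W=\pi_{W'}$.

\subsection{Relevant vectors}
A vector of $L$ is \emph{relevant} if it defines a facet of the Voronoi cell of $L$. The set $\rel(L)$ of all relevant vectors is preserved by isometries, and it spans $\mQ L$ because the cell is bounded. The bound in the next lemma is classical, and the algorithm is due to D.~Micciancio and P.~Voulgaris~\cite{MV}.

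\begin{lemma}\label{relevant}
If $L$ has rank $n$, then $|\rel(L)|\le 2(2^n-1)$, and $\rel(L)$ can be found deterministically in time $2^{O(n)}s^{O(1)}$.
\end{lemma}

\subsection{Finite matrix groups}\label{groups}
By Minkowski's lemma, a finite group $G\le\GL_n(\mZ)$ acts faithfully on $(\mZ/3\mZ)^n$. Hence the order of each of its elements is less than $3^n$, and the standard permutation group algorithms~\cite{Seress} apply to $G$ in time $2^{O(n)}s^{O(1)}$. A subgroup is given by generators, and a coset by a subgroup and a representative. Suppose that $G$ acts on some set in an efficiently computable way and a given point has an orbit of size $2^{O(n)}$. Then this orbit, a transversal, and the stabilizer can be found within the same time, by means of Schreier generators.

\subsection{Complexity}
The \emph{size} of a lattice, a vector, or a subspace is the largest bit length of a number in its description. Orthogonal projections, the lattices $L\cap W$ and $L/W$, and a basis of the lattice generated by a finite subset of $L$ are computed in polynomial time using the Hermite normal form~\cite{Schrijver}. By the usual determinant bounds, each of these operations multiplies the size by at most $n^{O(1)}$. The same holds for the passage to automorphisms and to relevant vectors (the length of the latter is at most the sum of the lengths of the basis vectors). Below, such operations are nested to depth $O(\log^2n)$. So all numbers that occur have size $n^{O(\log^2n)}s$, which does not affect the bound $2^{O(n)}s^{O(1)}$.

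To count the branches of a computation, we use Kraft's inequality in the following form.

\begin{lemma}\label{kraft}
Let every edge of a finite rooted tree have a price $p\ge 0$, so that $\sum 2^{-p}\le 1$ over the edges going down from any node. If every path from the root to a leaf has total price at most $P$, then there are at most $2^P$ leaves.
\end{lemma}
\begin{proof}
By induction on the depth, the numbers $2^{-p}$, where $p$ runs over the total prices of the paths from the root to the leaves, have sum at most $1$.
\end{proof}

\section{Canonical bases}\label{scan}

In this section, we assume Theorem~\ref{split} and deduce Theorem~\ref{main}.

Let $B=(b_1,\ldots,b_n)$ be a basis of $L$. Put $E_i=\grp{b_1,\ldots,b_i}$ and $L_{(i,j]}=\pi_{E_i}(L\cap E_j)$. A \emph{splitting tree} of $B$ is a binary tree whose nodes are intervals, whose root is $(0,n]$, whose leaves are singletons, and in which every inner node $(i,j]$ has children $(i,l]$ and $(l,j]$ such that
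$$
\pi_{E_i}(E_l)\in\cF(L_{(i,j]}).
$$
Each child has at most two thirds of the length of its parent. So the lengths of the nodes on a path from the root have sum at most $3n$.

\begin{lemma}\label{index}
Let $(i,j]$ be an inner node with children $(i,l]$ and $(l,j]$, and let a group $H\le\aut(L)$ leave $E_i$ and $E_j$ invariant. Then the stabilizer of $E_l$ has index at most $2^{c(j-i)}$ in $H$.
\end{lemma}
\begin{proof}
The group $H$ commutes with $\pi_{E_i}$. Therefore it acts on $L_{(i,j]}$ by isometries and permutes the members of $\cF(L_{(i,j]})$. It remains to note that $E_l=E_i+\pi_{E_i}(E_l)$.
\end{proof}

Let $L_1$ and $L_2$ be lattices of ranks $a$ and $b$ with chosen bases, so that $G=\aut(L_1)\times\aut(L_2)$ is a group of pairs of integer matrices. It acts on the abelian group $\mat_{a\times b}(\mQ/\mZ)$ by the rule
$$
gX=g_1Xg_2^{-1},\qquad g=(g_1,g_2).
$$
We represent the entries of $X$ by numbers in $[0,1)$. We order the positions by taking the rows from the bottom to the top and each row from left to right. Matrices are compared lexicographically with respect to this order.

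\begin{theorem}\label{least}
Suppose that $X$, generators of $G$, and splitting trees of the two bases are given, and put $n=a+b$. Then the coset of all $g\in G$ for which $gX$ is least can be found in time $2^{O(n)}s^{O(1)}$.
\end{theorem}
\begin{proof}
Denote by $E_i$ and $F_q$ the spans of the initial segments of the two bases. Put
$$
D(i,j,q)=\{(u,v):\ u>j,\ \text{ or }\ u>i\text{ and }v\le q\}.
$$
A matrix vanishes on $D(i,j,q)$ if and only if all its columns vanish below row $j$ and its first $q$ columns vanish below row $i$. This property is preserved by $g$ whenever $g_1$ leaves $E_i$ and $E_j$ invariant and $g_2$ leaves $F_q$ invariant. Hence such a $g$ takes two matrices that agree on $D(i,j,q)$ to two matrices that agree there.

A \emph{window} is a set $R=(i,j]\times(p,q]$ of positions, where $(i,j]$ and $(p,q]$ are nodes of the first and the second tree, and either $(i,j]$ is a leaf or $(p,q]$ is the root. The positions that precede $R$ form the set $P=D(i,j,p)$, and $P\cup R=D(i,j,q)$. Denote by $G_R$ the stabilizer of $E_i$, $E_j$, $F_p$, and $F_q$ in $G$. By the previous paragraph, $G_R$ preserves agreement on $P$ and agreement on $P\cup R$.

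We describe a procedure $\Min(R,H\sigma)$. Its input is a window $R$ and a coset $H\sigma\subseteq G$ such that $H\le G_R$ and all matrices $gX$, $g\in H\sigma$, agree on $P$. Its output is the set of those $g\in H\sigma$ for which the restriction of $gX$ to $R$ is least. This set is a coset of a subgroup of $H$, because $H$ preserves agreement on $P\cup R$. The theorem asks for $\Min((0,a]\times(0,b],G)$.

First, let $R$ be the single position $(j,q)$. The group $H$ acts on the matrices that agree with $\sigma X$ on $P$, taken modulo agreement on $P\cup R$. The entry in position $(j,q)$ identifies this set with $\mQ/\mZ$. If a matrix $\Delta$ vanishes on $P$ and $g\in H$, then
$$
(g\Delta)_{j,q}=(g_1)_{j,j}\,\Delta_{j,q}\,(g_2^{-1})_{q,q}=\pm\Delta_{j,q}.
$$
So $H$ acts on $\mQ/\mZ$ by mappings $x\mapsto\pm x+z$. A subgroup of index at most $2$ acts by translations. These translations form a finite subgroup of $\mQ/\mZ$, which is therefore cyclic, and its order is less than $3^n$ by Subsection~\ref{groups}. Thus the orbit of $\sigma X$ has at most $2\cdot 3^n$ points. We list it, take its least point, and compute the corresponding coset.

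Now let $|R|>1$. If $(i,j]$ is an inner node with children $(i,l]$ and $(l,j]$, put
$$
R_1=(l,j]\times(p,q],\qquad R_2=(i,l]\times(p,q],
$$
and let $H'$ be the stabilizer of $E_l$ in $H$. Otherwise $(p,q]$ has children $(p,l]$ and $(l,q]$. Then we put
$$
R_1=(i,j]\times(p,l],\qquad R_2=(i,j]\times(l,q],
$$
and let $H'$ be the stabilizer of $F_l$ in $H$. In both cases, $R_1$ immediately precedes $R_2$ and $H'\le G_{R_1}\cap G_{R_2}$. Write $H\sigma$ as a disjoint union of cosets $H'\tau$, and for each of them compute
$$
\Min(R_2,\Min(R_1,H'\tau)).
$$
Both calls have admissible inputs. The required output is the union of those results that give the least restriction to $R$. Its group is generated by the groups of these results and the quotients of their representatives.

By Lemma~\ref{index}, a call that splits an interval of length $\ell$ makes at most $2\cdot2^{c\ell}\le2^{(c+1)\ell}$ further calls. Along any branch, the lengths $\ell$ have sum at most $3a+3b=3n$. So there are $2^{O(n)}$ calls in all, and the work done inside each takes time $2^{O(n)}s^{O(1)}$.
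\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By induction on $n$, we define a nonempty set $\cB(L)$ of bases of $L$ such that all its members have the same Gram matrix and every isometry $L\to L'$ takes $\cB(L)$ to $\cB(L')$. These two properties imply that $\cB(L)$ is a single orbit of $\aut(L)$, and that the common Gram matrix depends only on the isometry class of $L$. For $n=1$, we take both bases of $L$.

Let $n\ge2$. Take $W\in\cF(L)$ and put $a=\dim W$, $b=n-a$. Take $B_1\in\cB(L\cap W)$ and $B_2\in\cB(L/W)$, with Gram matrices $Q_1$ and $Q_2$. The preimages in $L$ of the row $B_2$ have the form $B_2+B_1X$, where $X$ runs over one coset of $\mat_{a\times b}(\mZ)$ in $\mat_{a\times b}(\mQ)$. Choose $X$ with entries in $[0,1)$. We call the basis $(B_1,B_2+B_1X)$ of $L$ a \emph{candidate}, and $(a,Q_1,Q_2,X)$ its \emph{key}. The key determines the Gram matrix of the candidate, which is
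$$
\begin{pmatrix}Q_1&Q_1X\\X^TQ_1&Q_2+X^TQ_1X\end{pmatrix}.
$$
Let $\cB(L)$ consist of the candidates with the lexicographically least key. Both required properties follow from Theorem~\ref{split} and the induction hypothesis.

The algorithm returns one member of $\cB(L)$, a splitting tree of it, and generators of $\aut(L)$. It computes $\cF(L)$, and for every $W\in\cF(L)$ calls itself on $L\cap W$ and $L/W$. This gives bases $B_1$, $B_2$, their splitting trees, and the group $G=\aut(L\cap W)\times\aut(L/W)$. The candidates belonging to $W$ arise from the pairs $(B_1g_1^{-1},B_2g_2^{-1})$ with $g\in G$. Since
$$
(B_2+B_1X)g_2^{-1}=B_2g_2^{-1}+B_1g_1^{-1}(g_1Xg_2^{-1}),
$$
the key of such a candidate is $(a,Q_1,Q_2,gX)$. So Theorem~\ref{least} yields the coset $H_W\sigma_W$ of the best candidates belonging to $W$. Comparing the keys over all $W$, we obtain a basis $B\in\cB(L)$, belonging to $W_0$, say. A splitting tree of $B$ is obtained by joining the trees found for $L\cap W_0$ and $L/W_0$ under a new root; these trees remain valid when the two bases are moved by automorphisms.

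The stabilizer of $W_0$ in $\aut(L)$ acts regularly on the best candidates belonging to $W_0$. Its action on $L\cap W_0$ and $L/W_0$ identifies it with $H_{W_0}$, so we know its generators. To get generators of $\aut(L)$, we add, for each $W$ that attains the least key, the automorphism taking $B$ to one best candidate belonging to $W$.

A call in rank $n$ makes at most $2^{cn+1}$ calls in ranks at most $2n/3$. Hence there are $2^{O(n)}$ calls in all, and each spends time $2^{O(n)}s^{O(1)}$ apart from the recursion. Finally, two lattices are isometric if and only if the bases found for them have equal Gram matrices. In that case, the mapping of one basis to the other is an isometry.
\end{proof}

\section{Intersections of spheres}\label{ssph}

We begin with a bound on spherical codes whose scalar products are bounded from above only. Much sharper estimates are known in most ranges, see~\cite{KL}, but we need one that is uniform in all parameters. The first case of the proof follows an argument that we recall from the work of I.~Balla on codes near Rankin's bound.

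\begin{lemma}\label{code}
There is an absolute constant $c_0$ with the following property. If $t\ge5$ and $x_1,\ldots,x_N$ are unit vectors in $\mR^n$ with $x_i\cdot x_j\le1/t$ for all $i\ne j$, then
$$
N\le K(n,t):=6n\cdot2^{c_0nt^{-4/3}}.
$$
\end{lemma}
\begin{proof}
Put $\gamma=1/t$ and $g_{ij}=x_i\cdot x_j$, and let $g_{ij}^+$ and $g_{ij}^-$ be the positive and negative parts of $g_{ij}$. For $k\ge1$, the matrix $(g_{ij}^k)$ is the Gram matrix of the unit vectors $x_i^{\otimes k}$, which lie in a space of dimension $D_k=\binom{n+k-1}{k}$. It is therefore positive semidefinite, of trace $N$ and of rank at most $D_k$. Consequently,
\begin{equation}\label{moments}
\sum_{i,j}g_{ij}^k\ge0\qquad\text{and}\qquad\sum_{i,j}g_{ij}^{2k}\ge N^2/D_k.
\end{equation}

First, assume that $t^{3/2}\ge4n$. Fix $i$ and put
$$
A_i=\sum_jg_{ij}^-,\qquad S_i=\sum_j(g_{ij}^-)^2,\qquad u=\sum_jg_{ij}^-x_j.
$$
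Then $S_i=-u\cdot x_i$, so $S_i^2\le\|u\|^2\le S_i+\gamma A_i^2$. It follows that $S_i\le1+\sqrt\gamma A_i$. By~\eqref{moments} with $k=1$, we have $\sum_iA_i\le\sum_{i,j}g^+_{ij}\le N+\gamma N^2$, and
$$
N^2/n\le\sum_{i,j}g_{ij}^2\le(N+\gamma^2N^2)+N+\sqrt\gamma(N+\gamma N^2)\le3N+2\gamma^{3/2}N^2.
$$
Since $\gamma^{3/2}\le1/(4n)$, this gives $N\le6n$.

Now assume that $t^{3/2}<4n$, and put $k=\lceil25n/t^2\rceil$. Then $1\le k\le n$ and
$$
D_k\le(2en/k)^k\le(2et^2/25)^k\le(2\gamma)^{-2k}.
$$
By~\eqref{moments}, the mean of the numbers $g_{ij}^{2k}$ is at least $(2\gamma)^{2k}$. So the mean of the numbers $|g_{ij}|^{2k+1}$ is at least $(2\gamma)^{2k+1}$. On the other hand, the sum of the $g_{ij}^{2k+1}$ is nonnegative, whence
$$
\sum_{i,j}|g_{ij}|^{2k+1}\le2\sum_{i,j}(g_{ij}^+)^{2k+1}\le2N+2\gamma^{2k+1}N^2.
$$
Thus $2/N\ge(2^{2k+1}-2)\gamma^{2k+1}$, and $N\le t^{2k+1}$. Therefore
$$
\log N\le(50n/t^2+3)\log t=O(nt^{-4/3}),
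$$
because $\log t=O(t^{1/6})$ and $t^{1/6}<4nt^{-4/3}$.
\end{proof}

For the rest of the paper, $L$ is a lattice of rank $n\ge2$. Let $W$ be a subspace of $\mQ L$ with $\dim W<n/3$. A set $Z\subseteq L/W$ is said to be \emph{small}, \emph{balanced}, or \emph{large}, according as the number
$$
\dim(W+\grp{Z})=\dim W+\rk Z
$$
is less than $n/3$, lies in $[n/3,2n/3]$, or exceeds $2n/3$. Since $\dim W+1\le\lceil n/3\rceil\le2n/3$, a large set has rank at least $2$. A \emph{state} is a pair $(W,Y)$ in which $\dim W<n/3$ and $Y$ is a large finite subset of $L/W$.

Let $(W,Y)$ be a state. By a closed ball, an open ball, or a sphere \emph{in $Y$} we mean the intersection of $Y$ with the corresponding Euclidean set, centered at a point of $Y$. Denote by $\delta(Y)$ the least $\delta\ge0$ such that some closed ball of radius $\delta$ in $Y$ is not small. The center of such a ball of radius $\delta(Y)$ is called a \emph{critical point} of $Y$. Critical points exist, because $Y$ is large.

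\begin{lemma}\label{sphere}
Every open ball of radius $\delta(Y)$ in $Y$ is small. If $x$ is a critical point, then either the closed ball of radius $\delta(Y)$ centered at $x$ is balanced, or the sphere of this radius centered at $x$ is not small.
\end{lemma}
\begin{proof}
An open ball of radius $\delta(Y)$ is empty or is a closed ball of smaller radius, so it is small. In particular, its rank is less than $n/3$. If the closed ball at $x$ is not balanced, then it is large. Removing the open ball from it lowers the rank by less than $n/3$, so the remaining sphere is not small.
\end{proof}

The next theorem may be compared with the two-point bound in~\cite[Section~4]{LPZ}.

\begin{theorem}\label{descent}
Let $t\ge5$, and let $(W,Y_0),\ldots,(W,Y_t)$ be states such that $Y_{i+1}$ is the sphere of radius $\delta(Y_i)$ in $Y_i$ centered at a critical point $x_i$ of $Y_i$, for $0\le i<t$. Then $Y_t$ is covered by at most $K(n,t)$ open balls of radius $\delta(Y_t)$ in $Y_t$.
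\end{theorem}
\begin{proof}
Put $\delta_i=\delta(Y_i)$. Each $Y_i$ is large and so has at least two points. In particular, $\delta_0>0$. A ball in $Y_{i+1}$ is contained in the ball in $Y_i$ with the same center and radius. Hence $\delta_0\le\delta_1\le\cdots\le\delta_t$.
\medskip

{\bf Claim.} {\it For $1\le i\le t$, the set $Y_i$ lies on a Euclidean sphere with center $z_i$ and radius $r_i>0$ such that
$$
\gamma_i:=1-\frac{\delta_i^2}{2r_i^2}\le\frac1{i+1}.
$$}

For $i=1$, take $z_1=x_0$ and $r_1=\delta_0\le\delta_1$. Suppose that the claim holds for some $i<t$. Every $y\in Y_{i+1}$ is at distance $\delta_i$ from $x_i$, and both points lie on the $i$th sphere. Therefore $(y-z_i)\cdot(x_i-z_i)=\gamma_ir_i^2$. It follows that $Y_{i+1}$ lies on the sphere given by
$$
z_{i+1}=z_i+\gamma_i(x_i-z_i),\qquad r_{i+1}^2=r_i^2(1-\gamma_i^2).
$$
As $|Y_{i+1}|\ge2$, we have $r_{i+1}>0$ and hence $|\gamma_i|<1$. Using $\delta_{i+1}^2\ge\delta_i^2=2r_i^2(1-\gamma_i)$, we obtain
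$$
\gamma_{i+1}\le1-\frac{1-\gamma_i}{1-\gamma_i^2}=\frac{\gamma_i}{1+\gamma_i}\le\frac1{i+2}.
$$
This proves the claim.
\medskip

Let $M$ be a maximal subset of $Y_t$ whose points are at mutual distances at least $\delta_t$. The open balls of radius $\delta_t$ centered at the points of $M$ cover $Y_t$. The unit vectors $(x-z_t)/r_t$, $x\in M$, have pairwise scalar products at most $\gamma_t\le1/t$. Thus $|M|\le K(n,t)$ by Lemma~\ref{code}.
\end{proof}

The balls in Theorem~\ref{descent} are small, but their ranks can still be close to $n/3$. We lower these ranks by enlarging $W$. Let $(W,Y)$ be a state, let $(Z_x)_{x\in Y}$ be a family of small subsets of $Y$, and let $h\ge1$. For $X\subseteq Y$, put
$$
W_X=W+\sum_{x\in X}\grp{Z_x}.
$$
The set $X$ is said to be \emph{$h$-absorbing} if $\dim W_X-\dim W\ge h|X|$ and one of the following holds:
\begin{enumerate}
\item[(A1)] $W_X$ is balanced,
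\item[(A2)] $\dim W_X<n/3$, and $\rk\pi_{W_X}(Z_x)\le h$ for all $x\in Y$.
\end{enumerate}
In case (A2), the pair $(W_X,\pi_{W_X}(Y))$ is again a state, because $W_X+\grp{Y}=W+\grp{Y}$.

\begin{lemma}\label{absorb}
An $h$-absorbing set exists.
\end{lemma}
\begin{proof}
Start with $X=\varnothing$. As long as $\dim W_X<n/3$ and $\rk\pi_{W_X}(Z_x)>h$ for some $x$, add this $x$ to $X$. Each addition increases $\dim W_X$ by more than $h$ and, since $Z_x$ is small, by less than $n/3$. So the process ends with (A1) or (A2).
\end{proof}

The covering in Theorem~\ref{descent} depends on the choice of $M$, and there are too many such choices. We complete the section by showing how to replace it with an invariant partition. For a finite set $Z\subseteq L/W$, let $\Lambda(Z)$ be the lattice generated by $Z$. The \emph{classes} of $Z$ are its nonempty intersections with the cosets of $2\Lambda(Z)$. Denote by $\cC(Y)$ the smallest family of sets that contains $Y$ and contains the classes of each of its members. The members containing a given point form a chain, so $|\cC(Y)|\le|Y|^2$.

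\begin{lemma}\label{classes}
Let $(W,Y)$ be a state, and let $Y$ be covered by $K$ subspaces of dimension at most $h$. Let $Z$ have the least cardinality among the members of $\cC(Y)$ that are not small. Then $Z$ has at most $2^hK$ classes. If $Z$ is large, then all its classes are small.
\end{lemma}
\begin{proof}
Put $\Lambda=\Lambda(Z)$. If $U$ is one of the covering subspaces, then the lattice $\Lambda\cap U$ has rank at most $h$. So it consists of at most $2^h$ cosets of $2(\Lambda\cap U)\subseteq2\Lambda$. This gives the first statement.

If $Z$ is large, then $\rk Z\ge2$, and the group $\Lambda/2\Lambda$ is not cyclic. This group is generated by the image of $Z$. Hence $Z$ has at least two classes. They belong to $\cC(Y)$ and are proper subsets of $Z$, so they are small by the choice of $Z$.
\end{proof}

\section{Proof of Theorem~\ref{split}}\label{sproof}

\subsection{}
We describe a procedure that makes a sequence of choices and ends with a balanced subspace. The set $\cF(L)$ will consist of the outputs of all its runs. Whenever we say that the procedure \emph{stops at} a balanced set $Z$, the output is $W+\grp{Z}$.

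Let $m_0$ be the least power of $2$ that is at least $\max\{32,n+1\}$. The procedure starts with the state $(0,\rel(L))$ and performs a \emph{round} for each $m=m_0,m_0/2,\ldots,32$. We take the constant $c_0$ to be a positive integer and put
$$
h=m/8,\qquad t=t_m=\big\lceil(8c_0n/m)^{3/4}\big\rceil+4,
$$
so that $t\ge5$ and
\begin{equation}\label{K}
K(n,t)\le6n\cdot2^{m/8}.
\end{equation}
The round consists of the following steps, where $(W,Y)$ always denotes the current state.
\begin{enumerate}
\item[(R1)] Repeat $t$ times. Choose a critical point $x$ of $Y$. If the closed ball of radius $\delta(Y)$ centered at $x$ is balanced, stop at it. Otherwise consider the sphere with the same center and radius. If it is balanced, stop at it; if not, replace $Y$ with it.
\item[(R2)] For $x\in Y$, let $Z_x$ be the open ball of radius $\delta(Y)$ centered at $x$. Choose an $h$-absorbing set $X$. If $W_X$ is balanced, output it. Otherwise pass to the state $(W_X,\pi_{W_X}(Y))$.
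\item[(R3)] Choose a set $Z$ of the least cardinality among the members of $\cC(Y)$ that are not small. If $Z$ is balanced, stop at it. Otherwise replace $Y$ with $Z$.
\item[(R4)] For $x\in Y$, let $Z_x$ be the class of $Y$ containing $x$. Choose an $h$-absorbing set $X$. If $W_X$ is balanced, output it. Otherwise pass to the state $(W_X,Y^*)$, where
$$
Y^*=\bigcup_{x\in Y}\rel\big((L/W_X)\cap\grp{\pi_{W_X}(Z_x)}\big).
$$
\end{enumerate}
If all rounds are completed, the procedure makes one more step.
\begin{enumerate}
\item[(R5)] Choose a balanced subset of $Y$ and stop at it.
\end{enumerate}

\begin{lemma}\label{correct}
At every step, at least one choice is available, and every run outputs a balanced subspace. At the beginning of the round $m$ we have $|Y|\le n2^m$, and at step {\rm(R5)} we have $|Y|\le2^{16}n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{sphere}, the sphere that replaces $Y$ in (R1) is large, and the sets $Z_x$ in (R2) are small. By Lemma~\ref{classes}, the sets $Z_x$ in (R4) are small as well. So the absorbing sets exist by Lemma~\ref{absorb}. The set $Y^*$ lies in $L/W_X$ and has the same span as $\pi_{W_X}(Y)$, so $(W_X,Y^*)$ is a state. A balanced subset in (R5) is obtained by adding the vectors of $Y$ one at a time, since a single vector cannot turn a small set into a large one.

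Initially, $|Y|\le2^{n+1}\le n2^{m_0}$ by Lemma~\ref{relevant}. It remains to show that the round $m$, if completed, ends with $|Y^*|\le n2^{m/2}$. By Theorem~\ref{descent} and condition (A2), the set $Y$ obtained in (R2) is covered by at most $K(n,t)$ subspaces of dimension at most $h$. By Lemma~\ref{classes}, the set obtained in (R3) has at most $2^hK(n,t)$ classes. By (A2) and Lemma~\ref{relevant}, each class contributes at most $2^{h+1}$ vectors to $Y^*$. In view of~\eqref{K} and $m\ge32$,
$$
|Y^*|\le2^{2h+1}K(n,t)\le12n\cdot2^{3m/8}\le n2^{m/2}.\qedhere
$$
\end{proof}

\subsection{}
The runs of the procedure are the branches of a rooted tree, whose edges are the choices. We now estimate the size of this tree.

\begin{lemma}\label{count}
There is an absolute constant $c$ such that the procedure has at most $2^{cn}$ runs.
\end{lemma}
\begin{proof}
We assign the price $\log|Y|$ to a choice in (R1), the price $2\log|Y|$ to a choice in (R3), and the price $|Y|$ to a choice in (R5). An absorbing set of cardinality $k$, chosen in (R2) or (R4), gets the price
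$$
\log(n+1)+\log\binom{|Y|}{k}.
$$
Since $0\le k\le n$, these prices satisfy the hypothesis of Lemma~\ref{kraft}. So it suffices to show that every run has total price $O(n)$.

All choices of the round $m$ are made while $|Y|\le n2^m$. Below, $m$ runs over the powers of $2$ from $32$ to $m_0=O(n)$. The steps (R1) and (R3) contribute at most
$$
\sum_m(t_m+2)(m+\log n)=O\Big(\sum_m\big((n/m)^{3/4}+1\big)(m+\log n)\Big).
$$
This is $O(n)$, because
$$
\sum_mn^{3/4}m^{1/4}=O(n),\qquad\sum_mm=O(n),
$$
and the terms containing $\log n$ add up to $O(n^{3/4}\log n)$.

Consider an absorbing set of cardinality $k$, chosen in the round $m$, and let $d=\dim W_X-\dim W$. By definition, $km\le8d\le16n/3$, so $k\le6n/m\le n$. The function $k\log(en/k)$ increases for $0<k\le n$. Hence
\begin{equation}\label{binom}
\log\binom{|Y|}{k}\le km+k\log(en/k)\le8d+\frac{6n}{m}\log m,
\end{equation}
where the middle expression is read as $0$ if $k=0$. The subspace $W$ only grows, so the numbers $d$ of one run have sum at most $2n/3$. Moreover, the series $\sum_m(\log m)/m$ over the powers of $2$ converges, and there are $O(\log n)$ rounds. Thus the steps (R2) and (R4) contribute $O(n)$.

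Finally, the step (R5) contributes at most $2^{16}n$ by Lemma~\ref{correct}.
\end{proof}

\subsection{Proof of Theorem~\ref{split}.}
Let $\cF(L)$ be the set of the outputs of all runs. By Lemmas~\ref{correct} and~\ref{count}, it is nonempty and consists of at most $2^{cn}$ balanced subspaces. Every step is defined in terms of the lattice and its scalar product alone, without reference to a basis. Hence an isometry $L\to L'$ takes the runs for $L$ bijectively to the runs for $L'$, and so takes $\cF(L)$ to $\cF(L')$.

To compute $\cF(L)$, we traverse the tree of runs. It has depth $O(n)$ and therefore $2^{O(n)}$ nodes. At each node $|Y|=2^{O(n)}$, and the available choices can be listed in time $2^{O(n)}s^{O(1)}$, as follows. In (R1) and (R3), this is done directly from the definitions. In (R2) and (R4), we test all subsets of $Y$ of cardinality at most $6n/m$; there are $2^{O(n)}$ of them by the first inequality in~\eqref{binom}. In (R5), we test all subsets of $Y$. The sets $\rel(L)$ and $Y^*$ are found by Lemma~\ref{relevant}. This proves Theorem~\ref{split}, and with it Theorem~\ref{main}.\hfill$\square$

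\begin{remark}\label{sharp}
{\rm For $L=\mZ^n$, the orbit of every balanced subspace $W$ under $\aut(L)$ has size $2^{\Omega(n)}$. Indeed, let $P$ be the matrix of the orthogonal projection onto $W$, and let $\kappa$ be the number of components of the graph on $\{1,\ldots,n\}$ whose edges are the pairs $i\ne j$ with $P_{ij}\ne0$. The sign changes produce $2^{n-\kappa}$ distinct images of $W$, so we may assume that $\kappa\ge9n/10$. Then at least $4n/5$ vertices are isolated, and the corresponding diagonal entries of $P$ are $0$ or $1$. The trace of $P$ lies in $[n/3,2n/3]$, so the number of diagonal entries equal to $1$ lies between $2n/15$ and $2n/3$. Hence the permutations of coordinates produce $2^{\Omega(n)}$ distinct images of $W$.}
\end{remark}

\end{document}
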